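\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Alg}[1]{\mathrm{Alg}(#1)}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\wt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Products of sets of synthesis]{Products of sets of synthesis and tensor products of CSL algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondiscrete locally compact abelian group contains a compact set of
spectral synthesis $E$ such that $E\times E$ is not a set of synthesis. This settles the
product problem for spectral synthesis. The main step is to realise an arbitrary separable
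Banach space as a complemented subspace of the restriction algebra of a set of synthesis.
We also construct a commutative subspace lattice $\cl L$ such that:\\
(i) $\Alg{\cl L}\wt\Alg{\cl L}\neq\Alg{\cl L\otimes\cl L}$, so that $\Alg{\cl L}$ fails
Kraus's property $S_\sigma$.\\
(ii) $\Alg{\cl L}$ is synthetic, but $\Alg{\cl L\otimes\cl L}$ is not.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact abelian group and $A(G)\cong L^1(\widehat G)$ its Fourier
algebra. For a closed set $E\subset G$, let $I(E)$ be the ideal of functions in $A(G)$
vanishing on $E$, and let $J(E)$ be the closure of the functions with compact support
disjoint from $E$. These are the largest and the smallest closed ideals with hull $E$.
When they coincide, $E$ is a \emph{set of synthesis}. The \emph{restriction algebra}
$A(E)=A(G)/I(E)$ is regarded as an algebra of functions on $E$. The \emph{product problem}
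asks whether the Cartesian product of two sets of synthesis must be a set of synthesis.

There is a parallel problem in operator theory. For a complete lattice $\cl L$ of
projections on a Hilbert space, containing $0$ and $I$, let $\Alg{\cl L}$ be the algebra
of operators leaving their ranges invariant. When the projections commute, $\cl L$ is a
commutative subspace lattice (CSL) \cite{arv}, and $\Alg{\cl L}$ is a bimodule over a
maximal abelian selfadjoint algebra (masa). Write $\cl L_1\otimes\cl L_2$ for the complete
lattice generated by the projections $P_1\otimes P_2$, $P_i\in\cl L_i$, and $\wt$ for the
weak* closed span of elementary tensors. Gilfeather, Hopenwasser and Larson \cite{ghl}
raised the question of the validity of the \emph{tensor product formula}
\begin{equation}\label{tpf}
\Alg{\cl L_1}\wt\Alg{\cl L_2}=\Alg{\cl L_1\otimes\cl L_2}.
\end{equation}

The formula holds if $\cl L_1$ is a CSL of finite width \cite{hk} or a completely
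distributive CSL \cite{k2}. It holds whenever $\Alg{\cl L_1}$ has Kraus's property
$S_\sigma$ \cite{k1}, recalled below. Kraus \cite{k3} identified $S_\sigma$ with an
approximation property and showed that (\ref{tpf}) can fail for general lattices, but the
commutative case was left undecided. Eleftherakis and Todorov \cite{et} record as open both
the product problem and the question whether every weak* closed masa bimodule has
$S_\sigma$. They obtain positive answers for the product of an operator synthetic set with
a set of finite width, and for weak* closed spans of finitely many bimodules of finite
width. We know of no later solution to these problems.

We show that all of them have negative answers. Let $G$ be nondiscrete; for example, the
circle or the real line. We prove that every separable Banach space is isomorphic to a
complemented subspace of $A(E)$ for some compact set of synthesis $E\subset G$
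(Corollary \ref{univG}). From this we deduce that a set of synthesis $E$ has synthetic
products with all sets of synthesis exactly when $A(E)$ has the approximation property
(Theorem \ref{char}), and that $G$ contains a set of synthesis whose square fails synthesis
(Theorem \ref{square}). In the last section we construct a CSL $\cl L$ for which
(\ref{tpf}) fails with $\cl L_1=\cl L_2=\cl L$ (Theorem \ref{csl}).

Our way of transporting synthesis resembles that of Eleftherakis \cite{ele}. He associates with an
onto bilattice homomorphism spaces of intertwiners, in both directions, whose products span
a unital algebra. This carries synthesis from one bimodule to another and yields the
inverse image theorem of Shulman and Turowska \cite{st}; see
\cite[Theorems 4.2, 4.5 and 5.2]{ele}. Those theorems concern maps acting separately on two
variables. In Section 2 we prove an analogous inverse image theorem for the map that records the averages of
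blocks of coordinates in the Cantor group. In Section 3 we use this map to pull back a
convergent sequence which encodes a given Banach space.

Two other ideas should be credited. The estimate in Lemma \ref{lambda} is a discrete,
infinite dimensional version of Schwartz's observation \cite{sch} that the derivative of a
family of measures on spheres can have bounded Fourier transform. Recovering a Banach space
from a function space by differentiation is modelled on work on Lipschitz-free spaces
\cite{gk,go}. The passage from the Cantor group to other groups is due to Varopoulos
\cite{var}.

We now fix the remaining terminology. The projective tensor product of Banach spaces is
denoted by $\pt$.

\begin{definition}
A \emph{null tensor} in $X\pt Y$ is a nonzero element $z$ such that
$(\phi\otimes\psi)(z)=0$ for all $\phi\in X^*$ and $\psi\in Y^*$.
\end{definition}

\begin{theorem}\label{ap}
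$(i)$ \textup{(Grothendieck; see \cite[Proposition 4.6]{ryan})} A Banach space $X$ has the
approximation property if and only if there is no Banach space $Y$ for which $X\pt Y$
contains a null tensor.

$(ii)$ \textup{(Enflo \cite{enf})} There is a separable Banach space without the
approximation property.
\end{theorem}

If $\sum_n x_n\otimes y_n$ is a null tensor, with $\sum_n\|x_n\|\|y_n\|<\infty$, then by
the Hahn--Banach theorem the same series is a null tensor when $X$ is replaced by the closed
span of the $x_n$, or $Y$ by that of the $y_n$. Thus either space can be made separable.
Also, a null tensor remains one when $X$ and $Y$ are embedded as complemented subspaces of
larger spaces.

For a weak* closed space $\cl X\subset B(H)$, let $\cl X_\perp\subset B(H)_*$ be its
preannihilator and $\cl X_*=B(H)_*/\cl X_\perp$ its predual.

\begin{definition}\cite{k1}
The \emph{Fubini product} $\cl F(\cl X,\cl Y)$ of weak* closed spaces $\cl X\subset B(H)$
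and $\cl Y\subset B(K)$ consists of all $T\in B(H\otimes K)$ such that
$(\omega\otimes\tau)(T)=0$ for all normal functionals $\omega,\tau$ with
$\omega\in\cl X_\perp$ or $\tau\in\cl Y_\perp$. The space $\cl X$ has
\emph{property $S_\sigma$} if $\cl F(\cl X,\cl Y)=\cl X\wt\cl Y$ for every $\cl Y$.
\end{definition}

An operator $T$ leaves $P\otimes I$ invariant if and only if all its slices
$(\mathrm{id}\otimes\tau)(T)$ leave $P$ invariant. Hence, as observed in \cite{k1},
\begin{equation}\label{fub}
\Alg{\cl L_1\otimes\cl L_2}=\cl F(\Alg{\cl L_1},\Alg{\cl L_2}).
\end{equation}
The reflexive hull of $\cl X$ consists of the operators $T$ with
$T\xi\in\overline{\cl X\xi}$ for every vector $\xi$. A reflexive masa bimodule is
\emph{synthetic} if it is not the reflexive hull of a proper weak* closed subbimodule.

Throughout, $D$ is the Cantor group, a countably infinite product of copies of $\{-1,1\}$,
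written multiplicatively. Its characters $w$ are the finite products of coordinates, and
the norm of $A(D)$ is $\sum_w|\hat f(w)|$. The characters are real, so real functions have
real Fourier coefficients. Averaging $f\in A(D)$ over all but the first $n$ coordinates
gives locally constant functions converging to $f$ in norm. Consequently, for closed
$E\subset D$, the ideal $J(E)$ is the closure of the locally constant functions vanishing on
$E$. We put
$$E^*=\{(s,t)\in D\times D: st\in E\}.$$

\section{Intertwiners and inverse images}

The following lemma, stated for Banach spaces, parallels the argument of \cite[Theorem 4.5]{ele}.

\begin{lemma}\label{transfer}
Let $J_i\subset I_i$ be closed subspaces of a Banach space $A_i$, $i=1,2$. Let $\cl V$ be a
set of bounded operators $A_1\to A_2$ and $\cl W$ a set of bounded operators $A_2\to A_1$.
Suppose that
$$\cl V J_1\subset J_2,\qquad \cl W I_2\subset I_1,\qquad
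f\in\overline{\mathrm{span}}(\cl V\cl Wf)\quad\text{for all } f\in A_2.$$
If $I_1=J_1$, then $I_2=J_2$.
\end{lemma}

\begin{proof}
For $f\in I_2$ we have $\cl V\cl Wf\subset\cl VI_1=\cl VJ_1\subset J_2$, so $f\in J_2$.
\end{proof}

Given positive integers $N_1,N_2,\dots$, we arrange the coordinates of $D$ in blocks:
$$D=\prod_{j\geq1}D_j,\qquad D_j=\{-1,1\}^{N_j}.$$
Let $m_j(s)$ be the arithmetic mean of the coordinates of $s$ in the $j$th block. Then
$\|m_j\|_{A(D)}=1$. Define
$$\Phi:D\to[-1,1]^{\bb N},\qquad \Phi(s)=(m_j(s))_{j\geq 1},$$
and let $A_\Phi$ be the closed subalgebra of $A(D)$ of functions constant on the fibres of
$\Phi$.

\begin{theorem}\label{inverse}
Let $E$ be the inverse image under $\Phi$ of a closed set. If
$A_\Phi\cap I(E)\subset J(E)$, then $E$ is a set of synthesis.
\end{theorem}

\begin{proof}
Let $\Sigma_n=\prod_{j>n}\mathrm{Sym}(N_j)$, $n\geq0$. These compact groups act on $D$ by
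permuting coordinates within blocks, and the orbits of $\Sigma_0$ are the fibres of $\Phi$.
The action permutes the characters, each of which has an open stabiliser. So the induced
action on $A(D)$ is isometric and strongly continuous.

For $a\in D_1\times\dots\times D_n$, let $e_a$ be the indicator of the set of points
beginning with $a$, and let $c_a$ be the size of the orbit of $a$ under
$\prod_{j\leq n}\mathrm{Sym}(N_j)$. Using normalised Haar measures, define
$$V_a:A_\Phi\to A(D),\qquad V_ag=e_ag,$$
$$W_a:A(D)\to A_\Phi,\qquad W_af=c_a\int_{\Sigma_0}(e_af)\circ\theta\,d\theta.$$
Since $J(E)$ is an ideal, $V_a$ maps $A_\Phi\cap J(E)$ into $J(E)$. Since $E$ is
$\Sigma_0$-invariant, $W_a$ maps $I(E)$ into $A_\Phi\cap I(E)$.

If $s$ begins with $a$, then $e_a(\theta s)=1$ exactly when the first $n$ components of
$\theta$ fix $a$, which has probability $1/c_a$. Therefore
$$\sum_{a\in D_1\times\dots\times D_n}V_aW_af=\int_{\Sigma_n}f\circ\theta\,d\theta.$$
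The operators on the right are contractions, and each character is fixed by all but
finitely many of them. They thus converge strongly to the identity, and
Lemma \ref{transfer} applies.
\end{proof}

In the rest of this section we move sets of synthesis from $D$ to other groups. The next
lemma is known: (i) is due to Varopoulos \cite{var}, and for Kronecker sets (ii) is a case
of a theorem of Drury, quoted in \cite{sae}. We include a proof covering all groups at once.
Recall that $C(K_1)\pt C(K_2)$ is an algebra of functions on $K_1\times K_2$, because
$C(K_1)$ has the approximation property.

\begin{lemma}\label{kron}
Every nondiscrete locally compact abelian group $G$ contains Cantor sets $K_1,K_2$ such
that:

$(i)$ the formula $\rho f(x,y)=f(x+y)$ defines a bounded homomorphism of $A(G)$ onto
$C(K_1)\pt C(K_2)$; in particular, addition is a homeomorphism of $K_1\times K_2$ onto
$L=K_1+K_2$;

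$(ii)$ $L$ is a set of synthesis.
\end{lemma}

\begin{proof}
By \cite[Theorems 2.5.5 and 5.2.2]{rud}, $G$ contains a Cantor set $K$ which is either a
Kronecker set or a set of type $K_q$ in a closed subgroup of exponent $q>1$. In both cases
there is a closed subgroup $Z\neq\{1\}$ of $\bb T$ such that all characters map $K$ into
$Z$, and every continuous function $K\to Z$ is a uniform limit on $K$ of characters. Split
$K$ into two nonempty clopen sets $K_1,K_2$.

$(i)$ If $f=\int\varphi(\gamma)\gamma\,d\gamma$ with $\varphi\in L^1(\widehat G)$, then
$\rho f=\int\varphi(\gamma)\,\gamma\otimes\gamma\,d\gamma$. So $\rho$ is a contraction, and
the closure $C$ of the image of the unit ball contains every $\gamma\otimes\gamma$. Hence
$C$ contains $a\otimes b$ for all continuous $a:K_1\to Z$ and $b:K_2\to Z$. Fix
$z\in Z\setminus\{1\}$. Every continuous $\{-1,1\}$-valued function on $K_i$ has the form
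$(a-a')/(z-1)$ with $a,a'$ continuous and $Z$-valued, and the closed convex hull of the
continuous $\{-1,1\}$-valued functions is the real unit ball of $C(K_i)$. Thus $C$ contains
a ball about $0$, and $\rho$ is onto.

$(ii)$ If a function $g$ agrees near $L$ with an element of $A(G)$, let $[g]$ be the class
of that element in $A(G)/J(L)$; it does not depend on the choice. We use this notation also
for locally constant functions on $L$, extended to be locally constant near $L$. Fix
$e\in A(G)$ equal to $1$ near $L$. If $\chi$ is a unimodular multiple of a character and
$\psi\in A(\bb T)$, then $\|[\psi\circ\chi]\|\leq\|e\|\|\psi\|$.

Let $\eta>0$. As $\{1\}$ is a set of synthesis in $\bb T$, there are $\delta>0$ and
$\psi\in A(\bb T)$ with $\|e\|\|\psi\|\leq\eta$ and $\psi(\zeta)=\zeta-1$ for
$|\zeta-1|<\delta$. So for every clopen subset $\alpha$ of $L$ and every $\chi$ as above,
\begin{equation}\label{small}
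\sup_\alpha|\chi-1|<\delta\quad\Longrightarrow\quad
\|[1_\alpha][\chi-1]\|=\|[1_\alpha][\psi\circ\chi]\|\leq\eta\|[1_\alpha]\|.
\end{equation}

Choose locally constant maps $r_n:K\to K$ converging uniformly to the identity, with
$r_n(K_i)\subset K_i$. Define $R_n:L\to L$ by $R_n(x+y)=r_n(x)+r_n(y)$. Fix
$\gamma\in\widehat G$ and $n$. There are characters $\chi_l$ converging uniformly on $K$ to
$\gamma\circ r_n$, and hence uniformly on $L$ to $\gamma\circ R_n$. Applying (\ref{small}),
with $\eta$ arbitrarily small, to constant multiples of $\chi_l$ on each of the finitely
many level sets of $R_n$, we get $[\chi_l]\to[\gamma\circ R_n]$. In particular
$\|[\gamma\circ R_n]\|\leq\|e\|$. If $n$ is so large that
$\sup_L|\gamma\circ R_n-\gamma|<\delta$, then (\ref{small}) for $\chi_l\bar\gamma$ and
$\alpha=L$ gives, as $l\to\infty$,
$$\|[\gamma\circ R_n]-[\gamma]\|\leq\eta\|e\|^2.$$
Hence $[\gamma\circ R_n]\to[\gamma]$. For $f=\int\varphi(\gamma)\gamma\,d\gamma\in I(L)$,
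dominated convergence now yields
$$[f]=\int\varphi(\gamma)[\gamma]\,d\gamma
=\lim_n\int\varphi(\gamma)[\gamma\circ R_n]\,d\gamma=\lim_n[f\circ R_n]=0.$$
So $f\in J(L)$.
\end{proof}

\begin{theorem}\label{allgroups}
Let $E\subset D$ be a set of synthesis and $G$ a nondiscrete locally compact abelian group.
There is a compact totally disconnected set of synthesis $\widetilde E\subset G$ such that
$A(E)$ is isomorphic to a complemented subspace of $A(\widetilde E)$.
\end{theorem}

\begin{proof}
We follow \cite{var}. Take $K_1,K_2,L,\rho$ from Lemma \ref{kron}, and identify each $K_i$
with $D$ by a homeomorphism. Put $\cl T=C(D)\pt C(D)$, and let $\widetilde E\subset L$ be
the image of $E^*$ under addition. Then $I=\rho(I(\widetilde E))$ is the ideal of functions
in $\cl T$ vanishing on $E^*$. Since
$$\ker\rho=I(L)=J(L)\subset J(\widetilde E),$$
the ideal $J=\rho(J(\widetilde E))$ is closed, and $\widetilde E$ is a set of synthesis if
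$I=J$. A locally constant function on $L$ extends to a compactly supported element of
$A(G)$ which is locally constant near $L$. Hence $J$ contains all locally constant functions
vanishing on $E^*$.

Define $M:A(D)\to\cl T$ and $\Delta:\cl T\to A(D)$ by
$$Mf(s,t)=f(st),\qquad \Delta v(s)=\int_Dv(sr,r)\,dr.$$
They are contractions, since $Mw=w\otimes w$ and $\Delta(a\otimes b)=a*b$. Moreover
$\Delta M=\mathrm{id}$, $M(I(E))\subset I$ and $\Delta(I)\subset I(E)$. Thus $A(E)$ embeds
as a complemented subspace of $\cl T/I\cong A(\widetilde E)$.

For each character $w$ put $V_wf=(1\otimes w)Mf$ and $W_wv=\Delta((1\otimes w)v)$. Then
$W_w(I)\subset I(E)$ and, by considering locally constant $f$, we see that
$V_w(J(E))\subset J$. A change of variable gives
$$V_wW_wv(s,t)=\int_Dv(sr,tr)w(r)\,dr.$$
Summing over the characters that are trivial on an open subgroup, we obtain the average of
$v(sr,tr)$ over $r$ in that subgroup. This tends to $v$ in $\cl T$ as the subgroup shrinks.
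Lemma \ref{transfer} gives $I=J$.
\end{proof}

\section{Complemented subspaces of restriction algebras}

Let $t\in(-1,1)$ be rational. Call an integer $N\geq4$ \emph{admissible} for $t$ if
$N(1-t)/4$ is an integer. For such $N$, let $\sigma_{N,t}$ be the uniform probability
measure on the points of $\{-1,1\}^N$ whose coordinates have mean $t$. For
$S\subset\{1,\dots,N\}$ put
$$w_S(s)=\prod_{i\in S}s_i,\qquad \kappa_{N,t}(S)=\int w_S\,d\sigma_{N,t},\qquad
d(S)=\min\{|S|,N-|S|\}.$$

\begin{lemma}\label{sphere}
We have $\kappa_{N,t}(S)=1$ if $d(S)=0$, and $\kappa_{N,t}(S)=t$ if $d(S)=1$. As
$N\to\infty$ through admissible values,
$$\limsup_N\ \max_{d(S)\geq2}|\kappa_{N,t}(S)|\leq t^2.$$
\end{lemma}

\begin{proof}
A point of mean $t$ has $N(1-t)/2$ negative coordinates, an even number. So $w_S=w_{S^c}$
on the support of $\sigma_{N,t}$, and we may assume that $|S|=d(S)\leq N/2$. The first
assertion follows by symmetry.

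As $N\to\infty$, any fixed number of coordinates converge in distribution to independent
signs of mean $t$. Fix $l\geq2$. For $2\leq d\leq l$, the common value of
$\kappa_{N,t}(S)$ for $|S|=d$ tends to $t^d$.

If $l<|S|\leq N/2$, choose $l$ disjoint pairs $(i_r,i_r')$ with $i_r\in S$ and
$i_r'\notin S$. On the set where $s_{i_r}\neq s_{i_r'}$ for some $r$, interchange the two
coordinates of the first such pair. This is a measure preserving involution which changes
the sign of $w_S$. Hence
$$|\kappa_{N,t}(S)|\leq\sigma_{N,t}\{s:s_{i_r}=s_{i_r'}\text{ for }r=1,\dots,l\}.$$
The right side does not depend on $S$ and tends to $((1+t^2)/2)^l$. The upper limit in the
statement is therefore at most $\max\{t^2,((1+t^2)/2)^l\}$. Let $l\to\infty$.
\end{proof}

We now fix an infinite dimensional separable complex Banach space $X$ and $\varepsilon>0$.
Apply Markushevich's theorem \cite[Section 1.f]{lt} to the underlying real space. It gives
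vectors $x_k$ and bounded real linear functionals $x_k^*:X\to\bb R$, $k\geq1$, such that
$x_k^*(x_l)=\delta_{kl}$, the real span $X_0$ of the $x_k$ is dense, and the $x_k^*$
separate the points of $X$. We normalise so that $\|x_k^*\|=1$, and choose rational numbers
$h_k\in(0,1/2]$ with
$$6\sum_{k\geq1}h_k\|x_k\|\leq\varepsilon.$$

Let $(y_j)_{j\geq1}$ enumerate the finite rational linear combinations of the $x_k$ that
have norm at most $1$. Put
$$t_{0j}=0,\qquad t_{kj}=h_kx_k^*(y_j)\quad(k\geq1).$$
These numbers are rational, and $|t_{kj}|\leq h_k$ for $k\geq1$. For each $j$ only finitely
many of them are nonzero. By Lemma \ref{sphere} we can therefore choose $N_j$ admissible
for all $t_{kj}$, $k\geq0$, and so large that
\begin{equation}\label{choice}
|\kappa_{N_j,t_{kj}}(S)|\leq2h_k^2,\qquad|\kappa_{N_j,0}(S)|\leq2h_k^2
\qquad\text{if }t_{kj}\neq0\text{ and }d(S)\geq2.
\end{equation}
We use these block lengths to define $m_j$, $\Phi$ and $A_\Phi$ as in Section 2. For
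$k\geq0$ let
$$E_k=\{s\in D:m_j(s)=t_{kj}\text{ for all }j\},\qquad
\sigma_k=\bigotimes_{j\geq 1}\sigma_{N_j,t_{kj}},$$
and let $E=\bigcup_{k\geq0}E_k$. The probability measure $\sigma_k$ is carried by $E_k$; we
write $\sigma_k(f)=\int f\,d\sigma_k$. The points $(t_{kj})_j$ converge coordinatewise to
$(t_{0j})_j$ as $k\to\infty$. Thus $E$ is the inverse image under $\Phi$ of a closed set.

\begin{lemma}\label{lambda}
There is a complex linear map $\Lambda:A(D)\to X$ with $\|\Lambda\|\leq1+\varepsilon$ such
that
\begin{equation}\label{key}
h_kx_k^*(\Lambda f)=\sigma_k(f)-\sigma_0(f)
\end{equation}
for all $k\geq1$ and all real $f\in A(D)$. Moreover, $\Lambda(I(E))=0$ and
$\Lambda m_j=y_j$ for all $j$.
\end{lemma}

\begin{proof}
Fix a character $w=\bigotimes_jw_{S_j}$, where all but finitely many $S_j$ are empty. Put
$d_j=d(S_j)$ and $a_{kj}=\kappa_{N_j,t_{kj}}(S_j)$. Then $|a_{kj}|\leq1$ and
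$\sigma_k(w)=\prod_ja_{kj}$. If there is exactly one index $j$ with $d_j=1$, put
$$u(w)=\Big(\prod_{i\neq j}a_{0i}\Big)y_j,\qquad\text{so that}\qquad
h_kx_k^*(u(w))=t_{kj}\prod_{i\neq j}a_{0i}.$$
Otherwise put $u(w)=0$. In both cases $\|u(w)\|\leq1$. We claim that, for $k\geq1$,
\begin{equation}\label{rem}
r_k(w):=\sigma_k(w)-\sigma_0(w)-h_kx_k^*(u(w))\quad\text{satisfies}\quad
|r_k(w)|\leq6h_k^2.
\end{equation}
Let $Q=\{j:t_{kj}\neq0,\ d_j\geq1\}$, and note that $a_{kj}=a_{0j}$ for $j\notin Q$. There
are four cases.

(a) $Q$ is empty. Then $\sigma_k(w)=\sigma_0(w)$. Any $j$ with $d_j=1$ has $t_{kj}=0$, so
$x_k^*(u(w))=0$. Thus $r_k(w)=0$.

(b) $Q=\{j\}$ and $d_j=1$. Then $\sigma_0(w)=0$ and
$\sigma_k(w)=t_{kj}\prod_{i\neq j}a_{0i}$. If no other index $i$ has $d_i=1$, this equals
$h_kx_k^*(u(w))$. If some other index $i$ has $d_i=1$, then $a_{0i}=0$ and $u(w)=0$. In
either event $r_k(w)=0$.

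(c) Some $i\in Q$ has $d_i\geq2$. Each of the three terms of $r_k(w)$ is then either zero or
a product of numbers of modulus at most $1$, one of which is $a_{ki}$ or $a_{0i}$. By
(\ref{choice}), each has modulus at most $2h_k^2$.

(d) $Q$ has at least two elements, and $d_j=1$ for all $j\in Q$. Then $u(w)=0$,
$\sigma_0(w)=0$ and $|\sigma_k(w)|\leq h_k^2$.

This proves (\ref{rem}). Define
$$\Lambda w=u(w)+\sum_{k\geq1}\frac{r_k(w)}{h_k}\,x_k.$$
The series converges absolutely and $\|\Lambda w\|\leq1+\varepsilon$. So
$\Lambda f=\sum_w\hat f(w)\Lambda w$ defines an operator of norm at most $1+\varepsilon$.
By biorthogonality, (\ref{key}) holds for characters, and hence for all real $f$.

If $f\in I(E)$ is real, then (\ref{key}) gives $x_k^*(\Lambda f)=0$ for all $k$, so
$\Lambda f=0$. Taking real and imaginary parts, we get $\Lambda(I(E))=0$. Finally,
$h_kx_k^*(\Lambda m_j)=t_{kj}=h_kx_k^*(y_j)$ for all $k$, so $\Lambda m_j=y_j$.
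\end{proof}

\begin{lemma}\label{lift}
For $x\in X$ and $\eta>0$ there is a real function $\ell\in A(D)$ such that
$$\|\ell\|\leq\|x\|+\eta,\qquad\Lambda\ell=x,\qquad\ell|_{E_0}=0,\qquad
\ell|_{E_k}=h_kx_k^*(x)\quad(k\geq1).$$
If $x\in X_0$, then $\ell$ can be chosen locally constant.
\end{lemma}

\begin{proof}
Let $F$ be the real span of $x_1,\dots,x_n$. The $y_j$ lying in $F$ are dense in its unit
ball. As $F$ is finite dimensional, their convex hull contains its open unit ball. So each
$x\in X_0$ is a finite sum $\sum_jb_jy_j$ with $b_j$ real and $\sum_j|b_j|\leq\|x\|+\eta$.

An arbitrary $x\in X$ is the sum of a series in $X_0$ whose norms add up to less than
$\|x\|+\eta/2$. It therefore has a representation of the same kind, possibly infinite.
In both cases $\ell=\sum_jb_jm_j$ has the required properties, since $\|m_j\|=1$,
$\Lambda m_j=y_j$ and $m_j|_{E_k}=t_{kj}$.
\end{proof}

\begin{lemma}\label{synth}
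$E$ is a set of synthesis.
\end{lemma}

\begin{proof}
By Theorem \ref{inverse}, it is enough to show that every real $g\in A_\Phi\cap I(E)$ lies
in $J(E)$. Let $g_n$ be the average of $g$ over $\prod_{j>n}D_j$. Then $g_n$ is a real
function of $m_1,\dots,m_n$, and $g_n\to g$ in $A(D)$. Put $z_n=\Lambda g_n$. We have
$$z_n\to\Lambda g=0,\qquad\sigma_0(g_n)\to\sigma_0(g)=0.$$

On $E_k$ the function $g_n$ has the constant value $\sigma_k(g_n)$. For fixed $n$ and all
large $k$ we have $t_{k1}=\dots=t_{kn}=0$, and so $\sigma_k(g_n)=\sigma_0(g_n)$. By
(\ref{key}), only finitely many of the numbers $x_k^*(z_n)$ are nonzero. Since the $x_k^*$
separate points,
$$z_n=\sum_kx_k^*(z_n)x_k\in X_0.$$
Let $\ell_n$ be the locally constant function given by Lemma \ref{lift} for $x=z_n$ and
$\eta=1/n$. Then
$$g_n-\sigma_0(g_n)1-\ell_n$$
is locally constant and, by (\ref{key}), vanishes on every $E_k$, $k\geq0$. It thus belongs
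to $J(E)$. As $\|\ell_n\|\leq\|z_n\|+1/n\to0$, these functions converge to $g$.
\end{proof}

\begin{theorem}\label{univ}
For every separable Banach space $X$ and every $\varepsilon>0$ there are a set of synthesis
$E\subset D$ and linear maps $U:X\to A(E)$, $\Lambda_E:A(E)\to X$ such that
$$\Lambda_EU=\mathrm{id}_X,\qquad\|U\|\leq1,\qquad\|\Lambda_E\|\leq1+\varepsilon.$$
\end{theorem}

\begin{proof}
Replacing $X$ by $X\oplus_1\ell^2$, we may assume that it is infinite dimensional. Take $E$
and $\Lambda$ as above, and let $\Lambda_E$ be the map induced by $\Lambda$ on $A(E)$. For
$x\in X$, let $U_0x$ be the function on $E$ equal to $0$ on $E_0$ and to $h_kx_k^*(x)$ on
$E_k$. By Lemma \ref{lift}, $U_0$ is a well defined real linear contraction into $A(E)$, and
$\Lambda_EU_0=\mathrm{id}_X$. The map
$$Ux=\tfrac12\big(U_0x-iU_0(ix)\big)$$
is a complex linear contraction, and $\Lambda_EUx=\frac12(x-i(ix))=x$.
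\end{proof}

Together with Theorem \ref{allgroups}, this gives the following.

\begin{corollary}\label{univG}
Let $G$ be a nondiscrete locally compact abelian group. Every separable Banach space is
isomorphic to a complemented subspace of $A(E)$ for some compact totally disconnected set of
synthesis $E\subset G$.
\end{corollary}

\section{Products of sets of synthesis}

The next lemma is a form of the classical relation between null tensors and semisimplicity
of tensor products; see Tomiyama \cite{tom}.

\begin{lemma}\label{prod}
Let $E$ and $F$ be sets of synthesis in locally compact abelian groups $G$ and $G'$. Then
$E\times F$ is a set of synthesis if and only if $A(E)\pt A(F)$ contains no null tensor.
\end{lemma}

\begin{proof}
We have $A(G\times G')=A(G)\pt A(G')$. The kernel $N$ of the quotient map onto
$A(E)\pt A(F)$ is the closure of
$$I(E)\otimes A(G')+A(G)\otimes I(F).$$
It is a closed ideal with hull $E\times F$, so $J(E\times F)\subset N$. The reverse
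inclusion holds because $I(E)=J(E)$, $I(F)=J(F)$, and compactly supported functions are dense
in a Fourier algebra. Hence $I(E\times F)/J(E\times F)$ is the space of all
$z\in A(E)\pt A(F)$ such that $(\delta_s\otimes\delta_t)(z)=0$ for $s\in E$, $t\in F$.

For such $z$, each function $(\delta_s\otimes\mathrm{id})(z)\in A(F)$ is zero. So for
$\psi\in A(F)^*$ the function $(\mathrm{id}\otimes\psi)(z)\in A(E)$ vanishes at every
$s\in E$, and $z$ is annihilated by all product functionals. Thus the nonzero elements of
$I(E\times F)/J(E\times F)$ are exactly the null tensors.
\end{proof}

\begin{theorem}\label{char}
Let $E$ be a set of synthesis in a locally compact abelian group, and let $G'$ be a
nondiscrete locally compact abelian group. The following are equivalent:

$(i)$ $A(E)$ has the approximation property.

$(ii)$ $E\times F$ is a set of synthesis for every set of synthesis $F$ in every locally
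compact abelian group.

$(iii)$ $E\times F$ is a set of synthesis for every compact set of synthesis $F\subset G'$.
\end{theorem}

\begin{proof}
Theorem \ref{ap} and Lemma \ref{prod} show that (i) implies (ii), and (iii) is a special
case of (ii). If (i) fails, there is a separable space $Y$ such that $A(E)\pt Y$ contains a
null tensor. By Corollary \ref{univG}, $Y$ embeds as a complemented subspace of $A(F)$ for a
compact set of synthesis $F\subset G'$. Then $A(E)\pt A(F)$ contains a null tensor, and
(iii) fails by Lemma \ref{prod}.
\end{proof}

\begin{theorem}\label{square}
Every nondiscrete locally compact abelian group $G$ contains a compact totally disconnected
set of synthesis $E$ such that $E\times E$ is not a set of synthesis in $G\times G$. The
algebra $A(E)$ fails the approximation property, and $A(E)\pt A(E)$ is not semisimple.
\end{theorem}

\begin{proof}
By Theorem \ref{ap} there are separable spaces $X,Y$ such that $X\pt Y$ contains a null
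tensor. Let $E$ be given by Corollary \ref{univG} for $X\oplus Y$. Both $X$ and $Y$ embed as
complemented subspaces of $A(E)$, so $A(E)\pt A(E)$ contains a null tensor $z$. By
Lemma \ref{prod}, $E\times E$ fails synthesis, and by Theorem \ref{ap}, $A(E)$ fails the
approximation property. Every character of $A(E)\pt A(E)$ is a product functional, so $z$
lies in the radical.
\end{proof}

The hypothesis on $G$ is necessary, since all subsets of a discrete abelian group are sets
of synthesis.

\section{Tensor products of CSL algebras}

Let $H=L^2(D)$, let $\cl D\subset B(H)$ be the multiplication masa, and let $P(\alpha)$ be
the projection onto $L^2(\alpha)$. For a closed set $E\subset D$, let $\cl U(E)$ be the space
of all $T\in B(H)$ such that
$$P(\beta)TP(\alpha)=0\quad\text{for all clopen }\alpha,\beta\text{ with }
(\alpha\times\beta)\cap E^*=\emptyset.$$
These rectangles form a countable cover of the complement of $E^*$. So $\cl U(E)$ is the
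reflexive masa bimodule $\mathfrak M_{\max}(E^*)$ of operators supported on $E^*$
\cite{arv,st}. We need the following transference theorem. It applies equally to the group
$D\times D$, which is isomorphic to $D$.

\begin{theorem}\label{fro}\cite{fro,spt}
The bimodule $\cl U(E)$ is synthetic if and only if $E$ is a set of synthesis.
\end{theorem}

The characters form an orthonormal basis of $H$. Let $p_w$ be the projection onto $\bb Cw$,
and write $\omega_{\xi,\eta}(T)=\langle T\xi,\eta\rangle$. We define contractions
$$\iota:A(D)\to B(H)_*,\qquad\iota f=\sum_w\hat f(w)\,\omega_{w,w},$$
$$\pi:B(H)_*\to A(D),\qquad\pi\omega=\sum_w\omega(p_w)\,w.$$
They satisfy $\pi\iota=\mathrm{id}$.

\begin{lemma}\label{predual}
We have $\iota(J(E))\subset\cl U(E)_\perp$ and $\pi(\cl U(E)_\perp)\subset J(E)$. If $E$ is
a set of synthesis, then $A(E)$ embeds as a complemented subspace of $\cl U(E)_*$.
\end{lemma}

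\begin{proof}
Suppose that $f$ vanishes on $E$ and is constant on the cosets of an open subgroup. With
$\alpha,\beta$ running over these cosets, the finite sums
$$\sum_w\hat f(w)\,w\otimes w\qquad\text{and}\qquad
\sum_{\alpha,\beta}f(\alpha\beta)\,1_\alpha\otimes1_\beta$$
both represent the function $f(st)$. Hence
$\iota f=\sum_{\alpha,\beta}f(\alpha\beta)\,\omega_{1_\alpha,1_\beta}$. If
$f(\alpha\beta)\neq0$, then $\alpha\times\beta$ misses $E^*$. So
$\iota f\in\cl U(E)_\perp$, and the first inclusion follows by density.

The space $\cl U(E)_\perp$ is the closed span of the functionals $\omega_{\xi,\eta}$ with
$\xi\in L^2(\alpha)$, $\eta\in L^2(\beta)$, where $\alpha\times\beta$ is a clopen rectangle
missing $E^*$. The function $\pi\omega_{\xi,\eta}=\xi*\bar\eta$ is supported in the compact
set $\alpha\beta$, which misses $E$. This proves the second inclusion. If $I(E)=J(E)$, then
$\iota$ and $\pi$ induce maps $A(E)\to\cl U(E)_*\to A(E)$ whose composition is the identity.
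\end{proof}

\begin{lemma}\label{slice}
Let $E\subset D$ be a set of synthesis and $\cl Y\subset B(K)$ a weak* closed space. If
$A(E)\pt\cl Y_*$ contains a null tensor, then
$$\cl U(E)\wt\cl Y\neq\cl F(\cl U(E),\cl Y).$$
\end{lemma}

\begin{proof}
Write the null tensor as $z=\sum_nf_n|_E\otimes\tau_n|_{\cl Y}$, where $f_n\in A(D)$,
$\tau_n\in B(K)_*$ and $\sum_n\|f_n\|\|\tau_n\|<\infty$. The dual of $A(E)\pt\cl Y_*$ is the
space of bounded operators from $A(E)$ to $\cl Y$. Since $z\neq0$, there is a bounded operator
$\Theta:A(D)\to\cl Y$ with
$$\Theta(I(E))=0,\qquad\sum_n\tau_n(\Theta f_n)=1.$$
The block diagonal operator $T=\sum_wp_w\otimes\Theta(w)$ is bounded, and
$$(\omega\otimes\tau)(T)=\tau(\Theta\pi\omega)\qquad(\omega\in B(H)_*,\ \tau\in B(K)_*).$$
This vanishes if $\tau\in\cl Y_\perp$ and, by Lemma \ref{predual}, if
$\omega\in\cl U(E)_\perp$. Thus $T\in\cl F(\cl U(E),\cl Y)$.

The normal functional $\Omega=\sum_n\iota f_n\otimes\tau_n$ satisfies $\Omega(T)=1$. Let
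$R\in\cl U(E)$ and $S\in\cl Y$. Since $I(E)=J(E)$, Lemma \ref{predual} shows that
$f\mapsto(\iota f)(R)$ defines a bounded functional on $A(E)$. So $\Omega(R\otimes S)$ is the
value of a product functional at $z$, which is $0$. Hence $T\notin\cl U(E)\wt\cl Y$.
\end{proof}

We pass from bimodules to algebras as in the proof of \cite[Theorem 3.1]{ele}. The pairs
$(P,Q)$ of projections in $\cl D$ with $Q\,\cl U(E)P=0$ form a strongly closed commutative
bilattice $\cl S(E)$, and
$$\cl L(E)=\{P\oplus Q^\perp:(P,Q)\in\cl S(E)\}$$
is a CSL on $H\oplus H$. Since $\cl S(E)$ contains all pairs $(P,0)$ and $(0,Q)$,
\begin{equation}\label{matrix}
\Alg{\cl L(E)}=\begin{pmatrix}\cl D&0\\ \cl U(E)&\cl D\end{pmatrix}.
\end{equation}

\begin{theorem}\label{csl}
There is a CSL $\cl L$ on a separable Hilbert space such that:

$(i)$ $\Alg{\cl L}\wt\Alg{\cl L}\neq\Alg{\cl L\otimes\cl L}$. In particular, $\Alg{\cl L}$
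fails property $S_\sigma$.

$(ii)$ $\Alg{\cl L}$ is synthetic, but $\Alg{\cl L\otimes\cl L}$ is not.
\end{theorem}

\begin{proof}
Let $E\subset D$ be given by Theorem \ref{square}, and put $\cl U=\cl U(E)$,
$\cl L=\cl L(E)$.

$(i)$ By Lemmas \ref{prod} and \ref{predual}, $A(E)\pt\cl U_*$ contains a null tensor. By
Lemma \ref{slice}, $\cl U\wt\cl U\neq\cl F(\cl U,\cl U)$. Write operators on
$(H\oplus H)\otimes(H\oplus H)$ as $4\times4$ matrices, and consider the entry corresponding
to the lower left corner of (\ref{matrix}) in both factors. For $\Alg{\cl L}\wt\Alg{\cl L}$
this entry is $\cl U\wt\cl U$. For $\Alg{\cl L\otimes\cl L}$ it is $\cl F(\cl U,\cl U)$, by
(\ref{fub}). So the algebras differ, and (\ref{fub}) shows that $S_\sigma$ fails.

$(ii)$ When a masa bimodule is written as a finite matrix with respect to projections in the
masa, its subbimodules and their reflexive hulls are determined entry by entry. A reflexive
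bimodule is therefore synthetic if and only if all its entries are. By Theorem \ref{fro},
$\cl U$ and $\cl D=\cl U(\{1\})$ are synthetic. Hence so is $\Alg{\cl L}$.

An operator belongs to $\cl F(\cl U,\cl U)$ if and only if its compressions to the rectangles
$$(\alpha\times D)\times(\beta\times D),\qquad(D\times\alpha)\times(D\times\beta)$$
vanish for all clopen $\alpha,\beta$ with $(\alpha\times\beta)\cap E^*=\emptyset$. The union
of these rectangles is the complement of $(E\times E)^*$. By compactness, any clopen rectangle
in that complement is a finite disjoint union of clopen rectangles, each contained in one of
them. Therefore
$$\cl F(\cl U,\cl U)=\cl U(E\times E).$$
By Theorem \ref{fro}, this entry of $\Alg{\cl L\otimes\cl L}$ is not synthetic.
\end{proof}

Up to a reordering of coordinates, $(E\times E)^*=E^*\times E^*$. So the proof also shows
that a product of two operator synthetic sets need not be operator synthetic, which answers
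the operator version of the product problem studied in \cite{et}.

Finally, the formula (\ref{tpf}) can fail for a CSL algebra and a von Neumann algebra.

\begin{corollary}
Let $\cl M$ be a subspace lattice such that the Banach space $\Alg{\cl M}_*$ fails the
approximation property. There is a CSL $\cl L$ on a separable Hilbert space such that
$\Alg{\cl L}$ is synthetic and
$$\Alg{\cl L}\wt\Alg{\cl M}\neq\Alg{\cl L\otimes\cl M}.$$
This applies when $\Alg{\cl M}$ is the von Neumann algebra $B(\ell^2)^{**}$.
\end{corollary}

\begin{proof}
There is a separable space $X$ such that $X\pt\Alg{\cl M}_*$ contains a null tensor. Choose
$E$ for $X$ by Theorem \ref{univ}, and put $\cl L=\cl L(E)$. As before, $\Alg{\cl L}$ is
synthetic. The lower left corners of the two algebras in the statement are
$\cl U(E)\wt\Alg{\cl M}$ and $\cl F(\cl U(E),\Alg{\cl M})$, and these differ by
Lemma \ref{slice}.

Every von Neumann algebra equals $\Alg{\cl M}$, where $\cl M$ is the projection lattice of
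its commutant. The space $B(\ell^2)$ fails the approximation property \cite{sza}, and hence
so does its dual \cite[Theorem 1.e.7]{lt}, which is the predual of $B(\ell^2)^{**}$.
\end{proof}

\end{document}
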